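# Efficient estimation of extremal dependence: the information bound for cluster sizes, ordinal patterns and tail dependence functions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how accurately extremal dependence can be estimated from the $k$ largest observations of a stationary time series with unknown margins. The results cover the extremal index, cluster size and ordinal pattern probabilities, the extremogram, and the stable tail dependence function. We identify the tangent space of the nonparametric max-stable model without assuming that the cluster measure has a density. We deduce convolution and local minimax bounds, and construct a rank-based estimator that attains the minimax bound. The classical estimators can be arbitrarily inefficient.

## 1. Introduction

Oesting and Schnurr [1] ask how long an extreme event lasts and what shape it has. They estimate the laws of run lengths and ordinal patterns by relative frequencies and prove asymptotic normality. Most nonparametric estimators of extremal dependence follow the same scheme. We ask how well these quantities can be estimated at all.

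**Previous results.** The limit theory of empirical estimators is well developed [2, 3, 4]. Disjoint blocks, sliding blocks and runs estimators all have the same asymptotic variance, called $V$ below, and combining runs estimators does not reduce it [5, 6]. For the empirical stable tail dependence function see [7, 8].

Other estimators have smaller variance in particular models, by using Pareto margins or observations below the threshold [9, 10, 11]. In the comparison made in [10], none is uniformly best. Block maxima methods are compared with one another in [12, 13].

Known lower bounds concern rates [14, 15] or parametric models [16]. Rank-based efficiency is understood for certain parametric copulas [17]. To my knowledge, no sharp nonparametric bound and no efficient estimator was known for the extremal index, the cluster size distribution, or even the tail dependence coefficient of i.i.d. pairs with unknown margins.

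**New results.**

1. We identify the tangent space of the full model (Theorem 1). The cluster measure may be singular, as it is for linear and max-autoregressive series.
2. We obtain a lower bound $V^*$, which already holds within max-stable series with unknown margins (Theorem 2).
3. One explicit rank-based estimator attains $V^*$, locally uniformly, under mixing, moment and bias conditions (Theorem 3).
4. We show that $V^*<V$ in broad classes, and compute $V^*/V$ for series with a single cluster shape (Theorem 4). In the max-autoregressive example of [1] with parameter $1/2$, the estimators of [1] for cluster sizes $1,2,3$ have efficiencies $1/2$, $0$ and $1/14$.

Efficiency here refers to a given threshold at which the bias is negligible. We do not treat the choice of $k$.

The estimator corrects the classical one using the observed threshold instability of other rank statistics. Projection on moment restrictions is a classical idea [18], and Drees [19] combines thresholds to reduce bias. The main difficulty is to prove that threshold stability exhausts the available information.

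## 2. Setting and results

### 2.1 Clusters and targets

Let $(X_t)$ be a stationary series in $\mathbb R^d$ with continuous margins $F_j$. A *site* is a pair $i=(t,j)$. We write $j(i)=j$, and $i+t'$ for the site shifted in time. An observation is represented by $x_i=\min\{(n/k)(1-F_j(X_{t,j})),1\}$, so small values are extreme.

A *cluster* is an array $x=(x_i)$ with entries in $(0,1]$ and a finite nonempty set of *exceedances* $\{i:x_i<1\}$, taken modulo time shifts. The space $E$ of clusters is a countable disjoint union of open cubes. Functions are set to zero at the array without exceedances, and mass mapped there is discarded.

Let $N(x)$ be the number of exceedances and $W(x)$ the length of the time interval they span. Put $N_j^z(x)=\#\{t:x_{t,j}<z\}$. For $b\in(0,1]^d$ and scalar $s\in(0,1]$, define
$$(\sigma_bx)_i=\min(x_i/b_{j(i)},1),\qquad S_sf=s^{-1}f\circ\sigma_s .$$
A finite measure $\lambda$ on $E$ is *homogeneous* if $\lambda(S_sf)=\lambda(f)$ for all $s$ and $f$. It is a *cluster measure* if also $\lambda(N_j^z)=z$. This is the cluster measure of [3] for standardized margins, written in reciprocal coordinates and censored at the threshold. For i.i.d. vectors, $W=1$.

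**Fix a cluster measure $\nu$ with $\nu(W^4)<\infty$.** Inner products and norms of functions are those of $L^2(\nu)$.

Let $H$ be *ordinal*: it depends only on the exceedance sites and on the order of the values within each margin. Assume that deleting one exceedance changes $H$ by at most a constant. Put $H_b=H\circ\sigma_b$ and $\Lambda(b)=\nu(H_b)$, extended to $(0,\infty)^d$ by homogeneity. The target is
$$\tau=\Lambda(a),\qquad a\in(0,1]^d .$$
We assume that $H_a$ is $\nu$-a.e. continuous and that $\Lambda$ is differentiable at $a$, with gradient $\dot\Lambda$. Differentiability is automatic for $d=1$, where we take $a=1$. The empirical estimator has influence function and asymptotic variance
$$\varphi=H_a-\sum_j\dot\Lambda_jN_j^{a_j},\qquad V=\|\varphi\|^2 .$$

The choice $H=1$ gives the extremal index when $d=1$, and the stable tail dependence function when $W=1$. Counting pairs of exceedances at a given lag gives the extremogram.

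The quantities in [1] are ratios $R=\nu(H')/\nu(H'')$, where $H'$ and $H''$ count runs, possibly of a specified length and pattern. Everything below is linear in $H$. It therefore applies to ratios on taking $H=(H'-RH'')/\nu(H'')$, and $V$ is then the variance found in [1].

### 2.2 The information bound

Let $\mathcal F$ be the linear span of the *elementary functions*
$$f(x)=\sum_{t\in\mathbb Z}\prod_{i\in A}\psi_i(x_{i+t}),\qquad A\ne\emptyset\text{ finite},\quad \psi_i\in C_c^\infty(0,1).$$
Define
$$Lf(y)=f(y)+\int\sum_iN_{j(i)}^{x_i}(y)\,\partial_if(x)\,\nu(dx).\tag{1}$$
This will be the influence function of the rank statistic built from $f$. If $|\partial_if|\le1$ for all $i$, then $|Lf|\le2N$. Put
$$\mathcal C=\overline{\operatorname{span}}\{L(S_sf-f):f\in\mathcal F,\ 0<s<1\},\qquad \mathcal T=\mathcal C^\perp,$$
$$\boxed{V^*=\operatorname{dist}(\varphi,\mathcal C)^2.}$$

The model with unknown margins is the set $\mathcal M$ of image measures $\gamma_\#\lambda$. Here $\lambda$ is homogeneous, and $\gamma$ acts on margin $j$ by an increasing homeomorphism $\gamma_j$ of $[0,1]$.

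We use the Hilbert space of half-densities $f\sqrt\mu$, whose norms are computed with any dominating measure. Write $\rho(\mu,\mu')=\|\sqrt\mu-\sqrt{\mu'}\|$. A *path with score* $h\in L^2(\nu)$ is a family $\mu_\varepsilon\in\mathcal M$ with
$$\sqrt{\mu_\varepsilon}=(1+\varepsilon h/2)\sqrt\nu+o(\varepsilon).$$

**Theorem 1.** *The set of scores is exactly $\mathcal T$.*

Let $k\to\infty$ and $k/n\to0$. A *$k$-tail estimator* is a function of thresholds $u_j$ and of the data $\max(X_{t,j},u_j)$, $t\le n$. Each $u_j$ is either a nonrandom level exceeded with probability $\sim k/n$, or the $k$-th largest value of margin $j$ over a prescribed set of $n-o(n)$ times.

A *loss* is a bounded, continuous, even function $\ell\ge0$ that is nondecreasing on $[0,\infty)$.

**Theorem 2.** *For each $\kappa>1$ there are laws $P_{n,\delta}$, $\delta\in\mathbb R$, of stationary max-stable series with transformed margins and target values $\tau_{n,\delta}$, with the following properties. The law $P_{n,0}$ is that of the unit Fréchet max-stable series with cluster measure $\nu$.*

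*(a) For every $k$-tail estimator $T_n$ and every loss,*
$$\sup_{D\text{ finite}}\liminf_n\max_{\delta\in D}E_{n,\delta}\,\ell\big(\sqrt k(T_n-\tau_{n,\delta})\big)\ge\int\ell\,d\mathcal N(0,V^*/\kappa).\tag{2}$$

*(b) If, for such an estimator, $\sqrt k(T_n-\tau_{n,\delta})$ has the same limit law for all $\delta$ and $\kappa$, then that law has $\mathcal N(0,V^*)$ as a convolution factor.*

*(c) The series can be modified below a level exceeded with probability $\sim\kappa k/n$ so that (2) holds for every estimator based on the whole sample.*

### 2.3 An efficient estimator

Choose a countable set of factors that is $C^1$-dense in $C_c^\infty(0,1)$. Enumerate as $g_q=S_{s_q}f_q-f_q$ all differences with rational $s_q$ and elementary $f_q$ built from these factors. Rescale each $f_q$ so that both $f_q$ and $S_{s_q}f_q$ satisfy $|A|^2\prod_i\|\psi_i\|_{C^2}\le1/2$. Then
$$|\partial_ig_q|\le1,\qquad\sum_{i'}|\partial_i\partial_{i'}g_q|\le1.\tag{3}$$
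The list does not depend on $\nu$, and the $Lg_q$ span a dense subspace of $\mathcal C$.

Cut the sample into $m$ blocks of length $r=o(n/k)$, separated by gaps of length $r'=o(r)$, and discard the gaps. Rank the retained observations from the top in each margin, giving ties their largest rank. Replace rank $R$ by $\min(R/k,1)$. This gives arrays $\hat B_1,\dots,\hat B_m$. Put
$$\hat\nu=\frac1k\sum_l\delta_{\hat B_l},\qquad \hat D_j=k^{1/4}\hat\nu(H_a-H_{a-k^{-1/4}e_j}),\qquad\hat\varphi=H_a-\sum_j\hat D_jN_j^{a_j}.$$
Define $\hat L$ by (1) with $\hat\nu$ in place of $\nu$. With $g=(g_1,\dots,g_J)$, set
$$\hat\beta=\arg\min_\beta\Big\{\hat\nu\big((\hat\varphi-\beta\cdot\hat Lg)^2\big)+|\beta|^2/J\Big\},$$
$$\hat\tau=\hat\nu(H_a-\hat\beta\cdot g),\qquad\hat v=\hat\nu\big((\hat\varphi-\hat\beta\cdot\hat Lg)^2\big).$$
Thus $\hat\tau$ is a $k$-tail estimator computed by one ridge regression.

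To state the conditions, let $p=k/(mr)$. Let $B_l$ be the array $(1-F_j(X_{t,j}))/p$ on block $l$, and put $\nu_n=(m/k)\operatorname{Law}(B_1)$. Functions on $E$ are applied to $B_l\wedge1$. On blocks, $H_b$ and $N_j^z$ also make sense at levels above $1$. For some $\kappa_0>1$ put $\bar N=\sum_jN_j^{\kappa_0}$. The law of the series and its target value $\tau_n$ may depend on $n$.

* **(A1) Mixing.** The joint law of the $B_l\wedge\kappa_0$ is within $o(1)$ in total variation of the product of its marginals.
* **(A2) Clusters.** The restriction of $\nu_n$ to $E$ converges weakly to $\nu$, and $\sup_n\nu_n(\bar N^4)<\infty$.
* **(A3) Bias.** For every $b_n\to a$,
$$\nu_n(H_{b_n})=\tau_n+\dot\Lambda\cdot(b_n-a)+o(k^{-1/2}+|b_n-a|).$$
Moreover $J\sqrt k\max_{q\le J}|\nu_n(g_q)|\to0$.

Condition (A1) holds if the $\beta$-mixing coefficient at lag $r'$ is $o(1/m)$. The last part of (A3) is a second-order condition on finite-dimensional laws. Indeed, integration by parts bounds $|\nu_n(g_q)|$ by the uniform error at level $p$ of the tail copula on the set $A$ defining $f_q$.

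**Theorem 3.** *Let $J\to\infty$ with $J\le\log k$.*

*(a) Under (A1)–(A3) there are numbers $v_n$ with $\limsup v_n\le V^*$ such that the Lévy distance between the law of $\sqrt k(\hat\tau-\tau_n)$ and $\mathcal N(0,v_n)$ tends to zero. Also $\hat v-v_n\to0$ in probability. If instead $J$ is fixed, the limit law is $\mathcal N(0,V_J)$, where $V_J\to V^*$ as $J\to\infty$.*

*(b) Let $k=o(\sqrt n)$, $r'=\lceil\sqrt k\rceil$ and $\sqrt k\ll r\ll nk^{-3/2}$. For every fixed $\delta$ and $\kappa$, the series of Theorem 2, including those of part (c), satisfy (A1)–(A3).*

Consequently, in the setting of (b), the supremum over $\kappa$ of the left side of (2) has minimum value $\int\ell\,d\mathcal N(0,V^*)$, and $\hat\tau$ attains it.

### 2.4 What the classical estimators lose

**Theorem 4.**

*(a) Let $d=1$ and $H=1$. If $V^*=V$, then the expected number of exceedances that a cluster gains when the threshold is lowered does not depend on its current size or ordinal pattern. In particular, if $N$ is bounded, then $V^*<V$ unless all exceedances within a cluster are equal $\nu$-a.e.*

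*(b) For the stable tail dependence function, if the spectral measure is concentrated on the interior of the simplex, then $V^*<V$ whenever $V>0$.*

*(c) Let $d=1$ and $\nu(f)=\theta\int_0^1f(zQ\wedge1)\,dz$, where $Q\in[1,\infty]^{\mathbb Z}$ is fixed, $Q_0=1$ and $\sum_tQ_t^{-1}=1/\theta$. Suppose that the multiplicative group $\Gamma$ generated by the finite $Q_t$ is nontrivial. Let $U$ be uniform on $(0,1)$. Put $G=\lfloor\log_\varrho(1/U)\rfloor$ if $\Gamma=\varrho^{\mathbb Z}$ with $\varrho>1$, and $G=\log(1/U)$ otherwise. If $V>0$, then*
$$V^*/V=\operatorname{Corr}^2\big(\varphi(UQ\wedge1),G\big).$$

Consider $X_t=Z_t+\psi Z_{t-1}$, with $0<\psi<1$ and nonnegative i.i.d. noise of tail index $\alpha$. Here $G$ is geometric with $P(G\ge1)=\psi^\alpha$, and $N=1+1_{\{G\ge1\}}$. Blocks and runs estimators of the extremal index therefore have efficiency $1-\psi^\alpha$, which can be arbitrarily small.

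For $X_t=\max(\psi X_{t-1},(1-\psi)Z_t)$ with unit Fréchet noise, $N=G+1$. The estimator in [1] of $\pi_l=(1-\psi)\psi^{l-1}$ therefore has efficiency
$$\frac{\pi_l\,(l(1-\psi)-1)^2}{\psi(1-\pi_l)}.$$
This gives the numbers quoted in the introduction.

## 3. Derivatives along paths

Write $\nabla_cf=\sum_ic_{j(i)}(x_i)\partial_if$ and $\dot G_{h,j}(z)=\langle h,N_j^z\rangle$. For $f\in\mathcal F$,
$$\langle h,Lf\rangle=\nu(hf)+\nu(\nabla_{\dot G_h}f),\qquad LS_sf=S_sLf,\qquad\nu(f+\nabla_{\mathrm{id}}f)=0.\tag{4}$$
The first identity is Fubini's theorem. The second follows from homogeneity and $N_j^{sz}=N_j^z\circ\sigma_s$. The third is the derivative of $\nu(S_sf)=\nu(f)$ at $s=1$.

Call a path *tame* if $W\le|\varepsilon|^{-1/2}$ holds $\mu_\varepsilon$-a.e.

**Lemma 1.** *Every score is the score of a tame path. For a tame path, $\mu_\varepsilon(W^4)=O(1)$.*

*Proof.* Put $M=|\varepsilon|^{-1/2}$. Then
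$$\mu_\varepsilon(W>M)^{1/2}\le\nu(W>M)^{1/2}+|\varepsilon|\,\|h1_{W>M}\|+o(\varepsilon)=o(\varepsilon).$$
Write $\mu_\varepsilon=\gamma_\#\lambda$. In each cluster of $\lambda$, keep only the values strictly below $z$, where $z\le1$ is the largest level for which these values span at most $M$ times. This operation commutes with every $\sigma_s$, so it preserves homogeneity. It changes $\mu_\varepsilon$ by $o(\varepsilon^2)$ in total variation, so it preserves the score. Finally, a tame path satisfies
$$\|W^2\sqrt{\mu_\varepsilon}\|\le\|W^2\|+M^2\rho(\mu_\varepsilon,\nu)=O(1).\qquad\square$$

For a tame path put $G_{\varepsilon,j}(z)=\mu_\varepsilon(N_j^z)$, which is a multiple of $\gamma_j^{-1}(z)$. Standardizing the margins gives the cluster measure
$$\nu_\varepsilon(f)=s^{-1}\int f\big((G_\varepsilon(x)/s)\wedge1\big)\,\mu_\varepsilon(dx),\qquad s\le\min_jG_{\varepsilon,j}(1).$$
By homogeneity it does not depend on $s$. Let $\Lambda_\varepsilon$ be the corresponding function $\Lambda$.

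**Lemma 2.** *For a tame path with score $h$, for $f\in\mathcal F$ and $0<s<1$, and as $\varepsilon\to0$ and $b\to a$,*
$$\nu_\varepsilon(f)=\nu(f)+\varepsilon\langle h,Lf\rangle+o(\varepsilon),\tag{5}$$
$$\Lambda_\varepsilon(b)=\tau+\dot\Lambda\cdot(b-a)+\varepsilon\langle h,\varphi\rangle+o(|\varepsilon|+|b-a|),\tag{6}$$
$$\langle h,S_s\varphi\rangle=\langle h,\varphi\rangle.\tag{7}$$
*Continuity of $H_a$ is not needed here.*

*Proof.* Lemma 1 and Cauchy–Schwarz give $\|N(\sqrt{\mu_\varepsilon}-\sqrt\nu)\|\to0$. Use the identity
$$(\mu_\varepsilon-\nu)(F)=\langle\sqrt{\mu_\varepsilon}-\sqrt\nu,\,F(\sqrt{\mu_\varepsilon}+\sqrt\nu)\rangle .$$
It shows that $(\mu_\varepsilon-\nu)(F)=O(\varepsilon)$ uniformly over $|F|\le N$. It also shows that
$$(\mu_\varepsilon-\nu)(F_\varepsilon)=\varepsilon\langle h,F\rangle+o(\varepsilon)\quad\text{if }|F_\varepsilon|\le CN\text{ and }F_\varepsilon\to F\ \ \nu\text{-a.e.}\tag{8}$$
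Hence $(G_\varepsilon-\mathrm{id})/\varepsilon$ is uniformly bounded and converges pointwise to $\dot G_h$.

For small $\varepsilon$ we have $\nu_\varepsilon(f)=\mu_\varepsilon(f\circ G_\varepsilon)$, because the factors of $f$ vanish near $1$. A Taylor expansion, with remainder $O(\varepsilon^2N)$, together with (4) and (8) gives (5).

Since $H$ is ordinal, $\Lambda_\varepsilon(b)=s^{-1}\mu_\varepsilon(H_z)$ with $z=G_\varepsilon^{-1}(sb)$. Almost no cluster has a value equal to $sa_j$. Thus (8) gives
$$z_j=sb_j-\varepsilon\langle h,N_j^{sa_j}\rangle+o(\varepsilon),\qquad\mu_\varepsilon(H_z)=\Lambda(z)+\varepsilon\langle h,H_{sa}\rangle+o(\varepsilon).$$
Expanding $\Lambda$ at $sa$ yields (6) with $S_s\varphi$ in place of $\varphi$. Taking $b=a$ shows that $\langle h,S_s\varphi\rangle$ does not depend on $s$. Now let $s\uparrow1$. $\square$

Since $\nu_\varepsilon(S_sf-f)=0$, equation (5) shows that **every score lies in $\mathcal T$**.

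## 4. Every element of $\mathcal T$ is a score

If $\nu$ is singular, an arbitrarily small change of margins can produce a measure orthogonal to $\nu$. So one cannot in general perturb dependence and margins separately. We instead perturb the generator of the scaling flow, show that the tilted measure is almost invariant under the new flow, and then make it exactly invariant.

### 4.1 Three lemmas

**Lemma 3.** *Let $\xi$ be a signed measure with $|\xi|(N)<\infty$, carried by clusters whose values all exceed $z_0\ge0$. If $\xi(f)=0$ for all elementary $f$ with factors supported in $(z_0,1)$, then $\xi=0$.*

*Proof.* Summing over time shifts lifts $\xi$ to arrays, and the lift is finite on each set $\{x_i<1\}$. By bounded convergence it vanishes on all sets $\{x_{i'}\in I_{i'},\ i'\in A\}$ with open intervals $I_{i'}\subset(z_0,1)$. Those with $i\in A$ form a generating $\pi$-system on $\{x_i<1\}$. So the lift vanishes, and hence so does $\xi$. $\square$

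The next lemma is a version of Hájek's argument for differentiating square roots of densities.

**Lemma 4.** *Suppose that finite positive measures satisfy $m_u=m_0+\int_0^uF_wm_w\,dw$, with $m_w(E)$ and $m_w(F_w^2)$ bounded. Then*
$$\sqrt{m_u}=\sqrt{m_0}+\frac12\int_0^uF_w\sqrt{m_w}\,dw.$$

*Proof.* With respect to $m_0+\int m_w\,dw$, choose densities satisfying $p_u=p_0+\int_0^uF_wp_w\,dw$ almost everywhere. Apply the chain rule to $\sqrt{p_u+\iota}$ and let $\iota\downarrow0$. The integrands are dominated by $|F_w|\sqrt{p_w}$. $\square$

**Lemma 5.** *Let $P_u\mu=e^u(\sigma_{e^{-u}})_\#\mu$. For every finite measure $\mu$ there is a homogeneous $\lambda$ with*
$$\rho(\lambda,\mu)^2\le C\Big(\rho(P_1\mu,\mu)^2+\int_0^1\rho(P_u\mu,\mu)^2du\Big),$$
*where $C$ is an absolute constant.*

*Proof.* Let $E_l=\{e^{-l}\le\min_ix_i<e^{1-l}\}$ for $l\ge1$, and let a subscript $l$ denote restriction to $E_l$. The map $\sigma_{1/e}$ sends $E_{l+1}$ onto $E_l$ and deletes $E_1$.

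Disintegrate $\mu_{l+1}=e^{-1}(P_1\mu)_lK_l$, where $K_l(y,\cdot)$ is a probability on $\sigma_{1/e}^{-1}\{y\}$ for every $y$. On the exceptional null set, use the point obtained by dividing the exceedance values of $y$ by $e$. Define
$$\lambda'_1=\mu_1,\qquad\lambda'_{l+1}=e^{-1}\lambda'_lK_l .$$
Then $P_1\lambda'=\lambda'$. Markov kernels contract $\rho$, so
$$\rho(\lambda'_{l+1},\mu_{l+1})\le e^{-1/2}\big[\rho(\lambda'_l,\mu_l)+\rho(\mu_l,(P_1\mu)_l)\big].$$
Taking $\ell^2$ norms in $l$ gives $\rho(\lambda',\mu)\le\rho(P_1\mu,\mu)/(\sqrt e-1)$.

The measure $\lambda=\int_0^1P_u\lambda'\,du$ is invariant under every $P_u$. The claim follows from convexity of $\rho^2$ and
$$\rho(P_u\lambda',\mu)\le e^{u/2}\rho(\lambda',\mu)+\rho(P_u\mu,\mu).\qquad\square$$

### 4.2 Completion of the proof of Theorem 1

**Step 1: smoothing.** The operators $S_{e^{-u}}$ form a strongly continuous semigroup on $L^2(\nu)$, with norms $e^{u/2}$. So do their adjoints $T_u$, which satisfy
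$$(T_uf)\nu=e^u(\sigma_{e^{-u}})_\#(f\nu).$$
By (4), $h\in\mathcal T$ if and only if $T_uh-h\perp L\mathcal F$ for all $u$. In particular, $\mathcal T$ is invariant under $T_u$.

For $h_0\in\mathcal T$ and a probability density $\chi\in C_c^\infty(0,\infty)$, put
$$h=\int\chi(u)T_uh_0\,du,\qquad\eta=\int\chi'(u)T_uh_0\,du,\qquad c=-\dot G_\eta .$$
Such $h$ are dense in $\mathcal T$. The set of scores is closed, because
$$\limsup_{\varepsilon\to0}|\varepsilon|^{-1}\inf_{\mu\in\mathcal M}\|\sqrt\mu-(1+\varepsilon h/2)\sqrt\nu\|$$
is Lipschitz in $h$. It therefore suffices to treat these $h$.

Since $\int\chi'=0$, we have $\eta\perp L\mathcal F$. Differentiating $T_uh$ and using (4), we obtain
$$h-T_uh=\int_0^uT_w\eta\,dw,\qquad\nu(\nabla_cf)=\nu(\eta f)\quad(f\in\mathcal F).\tag{9}$$
The formula $c(z)=-\int\chi'(u)e^u\dot G_{h_0}(e^{-u}z)\,du$ shows that $c$ is smooth on $(0,1]$. As $z\to0$,
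$$|c_j(z)|\le\|\eta1_{N_j^z>0}\|\,\|N_j^z\|=o(\sqrt z).$$

**Step 2: the perturbed flow.** By the last bound we can choose $0<z_\varepsilon=o(\varepsilon^2)$ such that $|\varepsilon c_j(z)|\le z/2$ on $[z_\varepsilon,1]$. Put $v_j(z)=z+\varepsilon c_j(z)$ there, and continue $v_j$ linearly to $v_j(0)=0$. Then $z/2\le v_j(z)\le3z/2$.

Let $\Phi_u$ be the coordinatewise flow of $v$, stopped at $1$. It is conjugate to scaling:
$$\Phi_u=\gamma\circ\sigma_{e^{-u}}\circ\gamma^{-1},\qquad\gamma_j^{-1}(z)=\exp\Big(-\int_z^1\frac{dy}{v_j(y)}\Big).$$
Put $P_u^\varepsilon\xi=e^u(\Phi_u)_\#\xi$ and $\mu=(1+\varepsilon h/2)^2\nu$. Note that $\sqrt\mu=(1+\varepsilon h/2)\sqrt\nu+o(\varepsilon)$. We shall prove that
$$\rho(P_u^\varepsilon\mu,\mu)=o(\varepsilon)\text{ for each }u\in(0,1],\quad\text{and is }O(\varepsilon)\text{ uniformly in }u.\tag{10}$$
Lemma 5, applied to $\gamma^{-1}_\#\mu$, then gives an element of $\mathcal M$ within $o(\varepsilon)$ of $\mu$. This is the required path.

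**Step 3: an evolution equation.** Let $\Psi_u$ be $\Phi_u$ followed by deletion of all exceedances with value at most $5z_\varepsilon$. Put $\tilde P_u\xi=e^u(\Psi_u)_\#\xi$.

Take an elementary $f$ with factors supported in $(5z_\varepsilon,1)$, and let $u\le1$. Since $e^{3/2}<5$, the function $f_u=e^uf\circ\Phi_u$ is elementary with factors supported in $(z_\varepsilon,1)$. It satisfies $\partial_uf_u=f_u+\nabla_vf_u$. By (4) and (9), $\frac d{du}\nu(f_u)=\varepsilon\nu(\eta f_u)$. Lemma 3 turns this into an identity of measures:
$$\tilde P_u\nu=\tilde P_0\nu+\varepsilon\int_0^u\tilde P_w(\eta\nu)\,dw.\tag{11}$$
Also $\|\tilde P_0\nu-\nu\|_{TV}=O(z_\varepsilon)=o(\varepsilon^2)$. Hence $\tilde P_u\nu\to\nu$ in total variation.

**Step 4: convergence of conditional expectations.** For $f\in L^2(\nu)$ define
$$R_u^\varepsilon f=\frac{d\tilde P_u(f\nu)}{d\tilde P_u\nu}\sqrt{\tilde P_u\nu}.$$
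The density here is the conditional expectation of $f$ given $\Psi_u$. Therefore $\|R_u^\varepsilon f\|\le e^{u/2}\|f\|$. We claim that
$$R_u^\varepsilon f\to(T_uf)\sqrt\nu\qquad(0<u\le1).\tag{12}$$
It suffices to consider bounded $f$.

Let $F$ be bounded and continuous on $E$, and put $f'=f-F\circ\sigma_{e^{-u}}$. Since $F\circ\Psi_u\to F\circ\sigma_{e^{-u}}$ almost everywhere, Step 3 gives
$$\tilde P_u(f\nu)-F\nu=\tilde P_u(f'\nu)+o(1)$$
in total variation. For $w<u$ and small $\varepsilon$, the flow $\Phi_u$ sends $[e^{-w},1]$ to $1$. Thus $\Psi_u$ factors through $\sigma_{e^{-w}}$, and
$$\|\tilde P_u(f'\nu)\|_{TV}\le e^{u-w}\|T_wf'\|_{L^1}.$$
As $w\uparrow u$, the right side tends to $\|T_uf-F\|_{L^1}$, which can be made arbitrarily small by the choice of $F$.

So $\tilde P_u(f\nu)\to(T_uf)\nu$ and $\tilde P_u\nu\to\nu$ in total variation. The densities defining $R_u^\varepsilon f$ are bounded by $\|f\|_\infty$, so they converge to $T_uf$ in $L^2(\nu)$. This proves (12).

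**Step 5: cancellation.** Lemma 4, together with (11), (12) and (9), gives
$$\sqrt{\tilde P_u\nu}=\sqrt\nu+\frac\varepsilon2\int_0^uR_w^\varepsilon\eta\,dw+o(\varepsilon)=\sqrt\nu+\frac\varepsilon2(h-T_uh)\sqrt\nu+o(\varepsilon).$$
Next,
$$\sqrt{\tilde P_u\mu}=E\big[(1+\varepsilon h/2)^2\mid\Psi_u\big]^{1/2}\sqrt{\tilde P_u\nu}=\sqrt{\tilde P_u\nu}+\frac\varepsilon2R_u^\varepsilon h+o(\varepsilon).$$
For bounded $h$ this is a Taylor expansion. It extends to $L^2(\nu)$ because, by the conditional Minkowski inequality, both expressions are $C|\varepsilon|$-Lipschitz in $h$.

By (12), the two terms containing $T_uh$ cancel. Hence $\rho(\tilde P_u\mu,\mu)=o(\varepsilon)$. The norm bound on $R_u^\varepsilon$ gives $O(\varepsilon)$ uniformly in $u$. Finally, the flow increases all values, so
$$\|P_u^\varepsilon\mu-\tilde P_u\mu\|_{TV}\le2e\,\mu(\min_ix_i\le5z_\varepsilon)=o(\varepsilon^2).$$
This proves (10) and Theorem 1. $\square$

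## 5. Proof of Theorem 2

**The series.** Let $\lambda$ be homogeneous with $0<\lambda(N_j^1)<\infty$. Start clusters at each integer time according to a Poisson process of intensity $\omega\lambda$, and let $Y$ be their coordinatewise minimum. For $z_i\le1$,
$$P(Y_i\ge z_i,\ i\in A)=e^{-\omega e_A(z)},\qquad e_A(z)=\lambda\big(\#\{t:x_{i+t}<z_i\text{ for some }i\in A\}\big).$$
The function $e_A$ is homogeneous of order one. So these laws are consistent as $\omega$ varies, and they define a stationary min-stable series $Z$ with $(Z/\omega)\wedge1\overset d=Y$.

Let $h$ be the projection of $\varphi$ on $\mathcal T$, so that $\|h\|^2=\langle h,\varphi\rangle=V^*$. By Theorem 1 and Lemma 1 there is a tame path $\mu_\varepsilon=\gamma_\#\lambda$ with score $h$. At $\varepsilon=0$ take $\gamma=\mathrm{id}$ and $\lambda=\nu$.

Set $\varepsilon=\delta/\sqrt k$ and $\omega=\kappa k/n$, and extend $\gamma_j$ by the identity beyond $1$. Let $P_{n,\delta}$ be the law of
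$$X_i=\frac1{\omega\,\gamma_{j(i)}(Z_i/\omega)}.$$
This is a max-stable series with transformed margins and cluster measure $\nu_\varepsilon$. By (6),
$$\tau_{n,\delta}=\tau+\delta V^*/\sqrt k+o(k^{-1/2}).$$
If $V^*=0$, the bounds are trivial. Assume $V^*>0$.

**Reduction to a Poisson experiment.** The array $\max(X,1/\omega)$ is a fixed function of a Poisson process of clusters with intensity $\omega\mu_\varepsilon$ per starting time. In each margin, the number of $t\le n$ with $X_{t,j}>1/\omega$ has mean $\sim\kappa k$. By the Poisson covariance bound its variance is at most $n\omega\mu_\varepsilon(N^2)=O(k)$. So the thresholds of a $k$-tail estimator exceed $1/\omega$ with probability tending to one.

The probability that some cluster starting before time $1$ reaches the sample is at most $\omega\mu_\varepsilon(W)\to0$. Thus, with probability tending to one for each $\delta$, the estimator equals a fixed function of the clusters starting in $[1,n]$. These can be generated from $k$ independent Poisson processes on $[0,1]\times E$, each of intensity $\kappa\,\mathrm{Leb}\otimes\mu_\varepsilon$.

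**The bound.** Poisson laws with intensities $\xi,\xi'$ have Hellinger affinity $\exp(-\rho(\xi,\xi')^2/2)$. The part of $\mu_\varepsilon$ singular to $\nu$ has mass $o(\varepsilon^2)$. It follows that the law of one such process is differentiable in quadratic mean at $\varepsilon=0$, with Fisher information $\kappa V^*$.

We apply the Hájek–Le Cam theorems [20, Theorems 8.8 and 8.11]. For i.i.d. observations from such a family with information $I>0$, and a parameter with derivative $D$, they give the convolution and local minimax bounds with law $\mathcal N(0,D^2/I)$. Here $D^2/I=V^*/\kappa$, which proves (a). Part (b) follows on letting $\kappa\downarrow1$ in the characteristic functions and using Lévy's continuity theorem.

For (c), replace all values $X_i\le1/\omega$ by independent uniform variables on $(0,1/\omega)$. The cluster measure is unchanged. The whole sample is now a function of $\max(X,1/\omega)$ and of noise whose law does not depend on $\delta$. The same argument then applies to every estimator. $\square$

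## 6. Proof of Theorem 3

### 6.1 Part (a)

By (A1) we may treat the censored blocks as independent. Put $\tilde\nu=k^{-1}\sum_l\delta_{B_l}$ and $\mathbb G=\sqrt k(\tilde\nu-\nu_n)$. Then $E\,\mathbb G(f)^2\le\nu_n(f^2)$ and $\nu_n(N_j^z)=z$.

Let $k\hat G_j(z)$ count the block values in margin $j$ that are at most $z$, so that $\hat B_l=\hat G(B_l)\wedge1$. Chebyshev's inequality on a grid of mesh $k^{-1/3}$, together with monotonicity, gives
$$\Delta:=\max_j\sup_{z<\kappa_0}|\hat G_j(z)-z|=O_P(k^{-1/3}).$$
In particular, with probability tending to one, the estimator depends only on the censored blocks.

**Step 1: the empirical estimator.** We have $\hat\nu(H_a)=\tilde\nu(H_{\hat a})$, where $\hat a_j$ is the $\lceil ka_j\rceil$-th smallest block value in margin $j$. Let $F_b$ be $H_b$ or $N_j^{b_j}$. Then $|F_b-F_{b'}|$ is at most a constant times the number of values between the two levels. Hence (A2) gives
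$$\nu_n((F_b-F_{b'})^2)\le C|b-b'|^{1/2}.$$

Cover $\{|b-a|\le M/\sqrt k\}$ by a bounded number of cubes of side $\iota/\sqrt k$. At their corners, $\mathbb G(F_b-F_a)=o_P(1)$. Within each cube, the counting bound limits the oscillation to $C\iota+o_P(1)$. Since $\iota$ is arbitrary, $\mathbb G(F_b-F_a)=o_P(1)$ uniformly on this set, for every $M$.

By monotonicity, $\sqrt k(\hat a_j-a_j)=-\mathbb G(N_j^{a_j})+o_P(1)$. With (A3), this gives
$$\sqrt k(\hat\nu(H_a)-\tau_n)=\mathbb G(\varphi)+o_P(1).\tag{13}$$
The same argument at $a-k^{-1/4}e_j$ shows that $\hat D_j\to\dot\Lambda_j$ in probability.

**Step 2: the correction terms.** Define $L_n$ by (1) with $\nu_n$. Taylor's formula and (3) give
$$\hat\nu(g_q)=\tilde\nu(g_q)+\iint K_q(x,y)\,\tilde\nu(dx)\,(\tilde\nu-\nu_n)(dy)+O(\Delta^2\tilde\nu(\bar N)),$$
where
$$K_q(x,y)=\sum_i\partial_ig_q(x)\,\#\{t:y_{t,j(i)}\le x_i\},\qquad|K_q(x,y)|\le\bar N(x)\bar N(y).$$
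Replacing $\tilde\nu(dx)$ by $\nu_n(dx)$ turns the double integral into $(\tilde\nu-\nu_n)(L_ng_q-g_q)$. The error is a degenerate V-statistic. Its diagonal part has $L^1$ norm $O(1/k)$, and its off-diagonal part has $L^2$ norm $O(1/k)$. Thus, uniformly in $q\le J$,
$$\sqrt k\,\hat\nu(g_q)=\sqrt k\,\nu_n(g_q)+\mathbb G(L_ng_q)+O_P(k^{-1/6}).\tag{14}$$

**Step 3: the regression.** We can write $L_ng_q(y)=g_q(y)+\sum_iw_{q,j(i)}(y_i)$, where
$$w_{q,j}(z)=\nu_n\Big(\sum_{i:j(i)=j}1_{x_i>z}\,\partial_ig_q\Big).$$
These functions are 1-Lipschitz and vanish at $1$.

Their empirical versions have uniform error $O_P(Jk^{-1/3})$. Indeed, replacing $\hat B_l$ by $B_l$ costs $O_P(\Delta)$ by (3), and the sampling error is controlled on the grid used for $\Delta$. Hence
$$|\hat Lg_q(\hat B_l)-L_ng_q(B_l)|\le O_P(Jk^{-1/3})\,\bar N(B_l),$$
uniformly in $q$ and $l$.

For $F\in\{H_a,N_1^{a_1},\dots,N_d^{a_d}\}$, the counting bound and Cauchy–Schwarz give
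$$k^{-1}\sum_l(F(\hat B_l)-F(B_l))^2=O_P(k^{-1/6}).$$
Now apply Chebyshev's inequality with (A2). All $\hat\nu$-inner products among these $F$ and the $\hat Lg_q$ are within $O_P(k^{-1/12})$ of the $\nu_n$-inner products among the $F$ and the $L_ng_q$.

Let $\hat\beta(F)$ and $\beta_n(F)$ be the ridge coefficients for the response $F$ under $\hat\nu$ and $\nu_n$. Both are linear in $F$. The inverse ridge matrices have norm at most $J$, so
$$|\hat\beta(F)-\beta_n(F)|=O_P(J^4k^{-1/12}).$$
Comparison with $\beta=0$ gives
$$|\beta_n(F)|^2\le CJ,\qquad\nu_n\big((\beta_n(F)\cdot L_ng)^2\big)\le C.$$
By (14), (A3) and $J\le\log k$, it follows that
$$\sqrt k\,\hat\beta(F)\cdot\hat\nu(g)=\mathbb G(\beta_n(F)\cdot L_ng)+o_P(1)=O_P(1).$$
Combine this with (13) and $\hat D_j\to\dot\Lambda_j$ to obtain
$$\sqrt k(\hat\tau-\tau_n)=\mathbb G(\varphi_n)+o_P(1),\qquad\varphi_n=\varphi-\beta_n(\varphi)\cdot L_ng.$$
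The same estimates give $\hat v-v_n\to0$ in probability, where $v_n=\nu_n(\varphi_n^2)$.

**Step 4: the limit.** The $v_n$ are bounded, and
$$\operatorname{Var}\mathbb G(\varphi_n)=v_n-(k/m)\nu_n(\varphi_n)^2=v_n+o(1).$$
Since $|\varphi_n|\le CJ\bar N$, we have $k^{-1}\nu_n(\varphi_n^4)\to0$. Lyapunov's theorem, along subsequences on which $v_n$ converges, gives the normal approximation.

For fixed $q$, the functions $w_{q,j}$ converge uniformly to their counterparts under $\nu$, by (A2) and the Lipschitz bound. So for each fixed, finitely supported $\beta$,
$$v_n\le\nu_n\big((\varphi-\beta\cdot L_ng)^2\big)+|\beta|^2/J\longrightarrow\|\varphi-\beta\cdot Lg\|^2.$$
Taking the infimum over $\beta$ gives $\limsup v_n\le V^*$.

For fixed $J$, the ridge problem converges to the one under $\nu$. Its squared residual norm $V_J$ is at least $V^*$, and tends to $V^*$ by the same comparison. $\square$

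### 6.2 Part (b)

Choose $1<\kappa_0<\kappa$. For large $n$, the modification in Theorem 2(c) then leaves the censored blocks unchanged.

The block values are $(1-e^{-Z_i})/p$, where $Z$ is the min-stable series of $\nu_\varepsilon$. On the relevant range they equal $Z_i/p+O(p)$. Represent $Z$ below level $2\kappa_0p$ by Poisson clusters, as in Section 5. By Section 3, $\nu_\varepsilon\to\nu$ weakly and $\nu_\varepsilon(W^4)=O(1)$.

Deleting the clusters with $W>r'$ makes the blocks independent. The probabilities that individual blocks are changed sum to $O(k/r'^4)\to0$. This proves (A1).

The count $\bar N(B_1)$ is dominated by a compound Poisson variable whose first four cumulants are $O(rp)$. This proves the moment condition in (A2).

Next compare a functional of a block with its sum over the clusters starting in that block. For functionals bounded by $C\bar N$, clusters crossing an end of the block contribute $O(p\,\nu_\varepsilon(NW))$ in expectation. Blocks met by two or more clusters contribute $O((rp)^2)$. Dividing by $rp$ gives the weak convergence in (A2). It also gives, uniformly for $b$ near $a$,
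$$\nu_n(H_b)=\Lambda_\varepsilon(b)+O(1/r+rp)=\Lambda_\varepsilon(b)+o(k^{-1/2}).$$
Together with (6), this is the first part of (A3).

For $g_q$, make the same comparison on each window $A$. Two or more clusters meet the window with probability $O(|A|^2p^2)$. The functions $f_q$ and $S_{s_q}f_q$ have the same windows and the same $\nu_\varepsilon$-integral. Their normalization therefore gives $\nu_n(g_q)=O(p)$, uniformly in $q$. Since $J\sqrt k\,p\to0$, (A3) follows. $\square$

## 7. Proof of Theorem 4

Note that $V^*=V$ holds exactly when $\varphi\in\mathcal T$. In that case $\varphi$ is itself a score, by Theorem 1.

**(a)** Here $\varphi=1-\theta N$ with $\theta=\nu(E)$. The function $D_u=T_uN-N\ge0$ is the conditional expected gain in exceedances when the exceedance probability of the threshold is multiplied by $e^u$.

For an ordinal event $A$, the functional $1_A-\nu(A)/\theta$ is its own influence function. Apply (7) to it with $h=\varphi$. Since $T_u\varphi-\varphi=-\theta D_u$, we get
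$$\nu(D_u1_A)=\nu(A)\,\nu(D_u)/\theta.$$
This is the first claim.

If $N$ is bounded, let $A$ be the event that $N$ equals its essential supremum. Then $D_u=0$ on $A$, so $D_u=0$ almost everywhere, for every $u$. Thus almost no cluster has two distinct exceedance values.

**(b)** The assumption means that $\nu(f)=\int_0^\infty Ef(zQ\wedge1)\,dz$ for a random $Q\in(0,\infty)^d$ with $EQ_j^{-1}=1$. By dominated convergence,
$$s^{-1}\nu\big(\min_jx_j<s,\ x_j\ge a_j\text{ for some }j\big)\to0\qquad(s\to0).$$
The function $\varphi$ is bounded, and is constant on $\{x_j<a_j\text{ for all }j\}$. Euler's identity gives $\nu(S_s\varphi)=\nu(\varphi)=0$. Hence $\langle\varphi,S_s\varphi\rangle\to0$. If $V^*=V$, then (7) says that this inner product equals $V$ for all $s$. So $V=0$.

**(c)** Identify $L^2(\nu)$ with functions of $z\in(0,1)$, so that $T_uh(z)=h(e^{-u}z)$. Let $\mathcal P$ be the space of $\Gamma$-invariant functions. It consists of the constants when $\Gamma$ is dense. We show that
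$$\mathcal T=\mathbb R\log z+\mathcal P.\tag{15}$$

Let $h=\alpha\log z+h_1$ with bounded $h_1\in\mathcal P$. Put
$$\mu_\varepsilon=e^{\varepsilon h}\nu,\qquad G_\varepsilon(z)=\int_0^ze^{\varepsilon h}\Big/\int_0^1e^{\varepsilon h}.$$
Then $G_\varepsilon(z/Q_t)=Q_t^{-1-\varepsilon\alpha}G_\varepsilon(z)$. So $G_\varepsilon$ maps $\mu_\varepsilon$ to a homogeneous measure with shape $Q^{1+\varepsilon\alpha}$, and $h$ is a score. Taking closures gives one inclusion in (15).

Conversely, take $h,\eta,c$ as in Step 1 of Section 4.2, and put $\bar c(z)=c(z)/z$. Fix $i\ne0$ with $Q_i<\infty$. By $C^1$ approximation with sums of products, the second identity in (9) applies to
$$f_\iota(x)=\sum_t\chi(x_t,x_{t+i})\,\iota\,\zeta\Big(\iota^{-1}\log\frac{x_{t+i}}{Q_ix_t}\Big).$$
Here $\chi\in C_c^\infty((0,1)^2)$, $\zeta\in C_c^\infty(\mathbb R)$ and $\zeta'(0)=1$. As $\iota\to0$, we have $f_\iota\to0$ and
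$$\nabla_cf_\iota\to\sum_t\chi(x_t,x_{t+i})\big(\bar c(x_{t+i})-\bar c(x_t)\big)1_{x_{t+i}=Q_ix_t},$$
both dominated by $CN$. Since $\chi$ is arbitrary, $\bar c(Q_iz)=\bar c(z)$ for $z<1/Q_i$. So $\bar c$ is $\Gamma$-invariant, and hence bounded.

It follows that $\nabla_cf=c(z)\frac d{dz}f(zQ\wedge1)$ for $f\in\mathcal F$. Integrate by parts in (9). The boundary term at $0$ vanishes because $zN(zQ\wedge1)\to0$. Lemma 3 gives
$$\eta=-c'=-\bar c-z\bar c',$$
which is $\Gamma$-invariant. The first identity in (9) says that $zh'=\eta$. Hence $h\in\mathbb R\log z+\mathcal P$. This space is closed and such $h$ are dense in $\mathcal T$, so (15) follows.

It remains to project the centred function $\varphi$ on $\mathcal T$. If $\Gamma$ is dense, the stated formula is immediate.

If $\Gamma=\varrho^{\mathbb Z}$, then $\mathcal P$ consists of the functions of the fractional part of $\log_\varrho(1/U)$, and $\mathcal T=\mathbb RG+\mathcal P$. The integer part $G$ is independent of the fractional part, and $\varphi$ is a function of $G$. The projection is therefore onto $G-EG$, which gives the formula. $\square$
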